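# Maximum likelihood in the nonparametric random coefficients binary choice model: minimax rates and asymptotic normality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $X$ and the sign of $X^\top\beta$, where $X$ and $\beta$ are independent unit vectors of $\mathbb R^d$ with unknown laws. Ichimura and Thompson proved that the nonparametric maximum likelihood estimator of the law of $\beta$ is consistent. We prove that it estimates the choice probabilities at the minimax rate $n^{-d/(4d-2)}$, with no logarithmic factor and no assumption on the law of $\beta$. Under identification conditions, it estimates that law at the minimax Wasserstein rate $n^{-1/(2d-1)}$. For $d\ge3$ and continuous densities, the fitted choice probabilities are asymptotically normal and centered at the truth, outside a set of regressor values of vanishing measure. This gives confidence intervals that need no smoothing parameter.

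**Contents.** 1 Introduction. 2 Preliminaries. 3 Identification of $G_0$. 4 Lower bounds. 5 Estimation by maximum likelihood. 6 Appendix.

## 1 Introduction

Random coefficients allow a discrete choice model to describe a population whose members value the same characteristics differently. With two alternatives and linear utilities, the choice of agent $i$ is
$$y_i=\operatorname{sign}(x_i^\top\beta_i),\qquad i=1,\dots,n.$$
The vector $x_i$ contains the differences between the characteristics of the alternatives, and usually a constant. The unobserved vector $\beta_i$ contains the tastes of the agent. Only directions matter, so both vectors are scaled to lie on the unit sphere $\mathbb S$ of $\mathbb R^d$, $d\ge2$, with surface measure $\sigma$. The triples $(y_i,x_i,\beta_i)$ are i.i.d. copies of $(Y,X,\beta)$.

For a measure $G$ on $\mathbb S$, put
$$p_G(x)=G(H_x),\qquad H_x=\{\beta\in\mathbb S:\ x^\top\beta>0\}.$$
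The objects of interest are the law $G_0$ of $\beta$ and the function $p_0=p_{G_0}$, which gives the demand for a product with new characteristics.

**Assumption 1.**
- (A1.1) $X$ is independent of $\beta$.
- (A1.2) $X$ has a density $f_X$, and $q(x)=f_X(x)+f_X(-x)$ is bounded.

**Assumption 2.**
- (A2.1) $\inf q>0$.
- (A2.2) The support $S_0$ of $G_0$ does not meet $-S_0$.

Assumption 1 leaves $G_0$ unrestricted. It allows Gaussian characteristics, and characteristics with a bounded density and compact support. Assumption 2 ensures identification. Condition (A2.2) holds when $S_0$ lies in an unknown open hemisphere. Condition (A2.1) is the lower bound on the design imposed in [10]. It requires heavy-tailed characteristics when $x_i$ contains a constant, and allows Gaussian ones otherwise. See [8] for identification without it. The density $f_X$ is unknown throughout.

Two methods of estimation are available. The first inverts the map $G\mapsto p_G$ by harmonic analysis. It was introduced by Gautier and Kitamura [9]. Gautier and Le Pennec [10] made it adaptive and minimax up to logarithmic factors, when $G_0$ has a density in a Besov body and $f_X$ is known.

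The second is the nonparametric maximum likelihood estimator (NPMLE) of Ichimura and Thompson [15]. It has no tuning parameter, does not involve $f_X$, and allows discrete or singular $G_0$. Gu and Koenker [13] made it computationally practical. Both papers prove consistency. When $d=2$ and $\beta$ lies in a known half circle, it is the current status estimator [6, 12], which converges at rate $n^{-1/3}$ to Chernoff's non-Gaussian distribution. For $d\ge3$ we know of no earlier rate or limit law under the hemisphere condition of [15]. Recent work on inference [16] concerns fixed-grid estimators and conservative intervals for average functionals.

This paper proves that the NPMLE is minimax in every dimension, and that its limit law is normal as soon as $d\ge3$.

The exponent of the rate is the one suggested by the $L^2$ entropy of the convex hull of half-space indicators [1, 5, 20]. When $p_0$ is bounded away from zero, the rate follows from that entropy by the method of van de Geer [22]. But the hemisphere condition forces $p_0$ to vanish somewhere, and likelihood ratios are then unbounded. We prove that the region where choice probabilities are small has a smaller entropy, by a power of their size. The limit law comes from decomposing the estimation error into independent terms attached to small caps of the sphere. All proofs are collected in Section 6.

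## 2 Preliminaries

The symbol $\lesssim$ denotes an inequality up to a constant factor, and $\simeq$ a two-sided one. We set
$$m=d-1,\qquad h=n^{-1/(2d-1)},\qquad r=h^{d/2}=n^{-d/(4d-2)},\qquad N=nr^2=h^{-m}.$$
Thus $n^{-1/2}=rh^{m/2}$ and $r^2=(h/n)^{1/2}$.

A cap is a closed ball of $\mathbb S$ for the Euclidean distance. We write $\check f(x)=f(-x)$ and $f^\pm=(f\pm\check f)/2$, and likewise for measures. The norm and scalar product of $L^2(\sigma)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Those of $L^2(a\sigma)$, for a weight $a$, carry the index $a$. The Wasserstein distance $\mathcal W_1(G,G')$ is the supremum of $\int\varphi\,d(G-G')$ over 1-Lipschitz functions $\varphi$.

### 2.1 Harmonic analysis

Let $\Delta$ be the Laplacian of $\mathbb S$, and let $W^s$, $s\in\mathbb R$, be its $L^2$ Sobolev spaces. Let $A_j$ be the smoothed projection used to construct needlets [10, 17]. It keeps the spherical harmonics of degree at most $2^j$ and removes those of degree at least $2^{j+1}$. The $A_j$ are uniformly bounded from finite measures to $L^1$, and $\|\varphi-A_j\varphi\|_\infty\lesssim2^{-j}$ for 1-Lipschitz $\varphi$. We put $\Lambda_0=A_0$ and $\Lambda_j=A_j-A_{j-1}$.

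Rotations act by $(Ru)(x)=u(R^{-1}x)$. Let $\mathcal M_\alpha$ be the Haar average of the rotations with $\|R-I\|\le\alpha$. This is a compact contraction of $L^2$. Its kernel is $O(\alpha^{-m})$, vanishes at distances larger than $\alpha$, and is invariant under simultaneous rotation of its arguments.

### 2.2 The operator

For a finite signed measure $\nu$, define
$$K\nu(x)=\frac12\int\operatorname{sign}(x^\top\beta)\,d\nu(\beta).$$
If $\nu$ has mass zero, then $K\nu(x)=\nu(H_x)$ a.e., and we use the right-hand side when a pointwise value is needed. In particular $p_G-p_0=K(G-G_0)$.

The operator $K$ is self-adjoint, commutes with rotations, and annihilates even measures. Its eigenvalue on the harmonics of odd degree $k$ has modulus $c_d\Gamma(k/2)/\Gamma((k+d)/2)$ [9, 10, 18]. Hence $K$ is an isomorphism from $W^s_{\rm odd}$ onto $W^{s+d/2}_{\rm odd}$.

For a cap $E$, let $V_E$ be the closure in $L^2$ of $\{K\nu:\ \nu\text{ carried by }E,\ \nu(E)=0\}$. Let $\Pi_E$ be the orthogonal projection onto $V_E$. The elements of $V_E$ vanish outside the band $\{x:\ x^\perp\cap E\ne\emptyset\}$.

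**Proposition 1.** *Let $a$ be even and continuous.*

*(i) If $\chi$ is even and smooth, then $T_\chi=K\chi K^{-1}$ is bounded on $L^2_{\rm odd}$, $T_\chi K\nu=K(\chi\nu)$, and $aT_\chi-T_\chi^*a$ is compact.*

*(ii) If two caps satisfy $E\cap(\pm E')=\emptyset$, then $\Pi_Ea\Pi_{E'}$ is compact.*

### 2.3 Localized perturbations

Fix a smooth function $\vartheta$ on $\mathbb R$ that vanishes on $[1,\infty)$ and has $\vartheta(0)=1$. Put
$$\rho_{\beta,\ell}=\ell^{2d}\Delta^d\big[\vartheta(|\cdot-\beta|^2/\ell^2)\big].$$
This function has integral zero and is supported in the cap of center $\beta$ and radius $\ell$. It is $O(1)$ and its gradient is $O(1/\ell)$. The value $K\rho_{\beta,\ell}(x)$ depends only on $x^\top\beta$, is $O(\ell^m)$, and is zero when $|x^\top\beta|>\ell$.

**Lemma 2.** *Let $E$ be a cap with $E\cap-E=\emptyset$, and let $\ell$ be small. If the $\rho_{\beta_k,\ell}$ have disjoint supports in $E$, then $f=\sum_k\omega_k\rho_{\beta_k,\ell}$ satisfies*
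$$\|f\|^2\simeq\ell^m\sum_k\omega_k^2,\qquad\|Kf\|^2\simeq\ell^{m+d}\sum_k\omega_k^2.$$

## 3 Identification of $G_0$

The choice probabilities determine the odd part of $G_0$, and (A2.2) recovers the rest. We need a quantitative form of this fact, in the spirit of the quantified Cramér–Wold theorem [3]. Let $\mathcal W_1^-$ be defined like $\mathcal W_1$, with odd test functions only.

**Proposition 3.** *For all probabilities $G$ and $G_0$,*
$$\mathcal W_1^-(G,G_0)\lesssim\|p_G-p_0\|^{2/d}.$$
*Under (A2.2), $\mathcal W_1(G,G_0)\lesssim\mathcal W_1^-(G,G_0)/\operatorname{dist}(S_0,-S_0)$. The constants depend only on $d$.*

Nothing is assumed about the support of $G$. An estimator therefore need not be told which hemisphere contains $\beta$.

## 4 Lower bounds

For a cap $E$ with $E\cap-E=\emptyset$, let $\mathcal D(E)$ be the set of probabilities on $E$ whose density is continuous on $E$ and lies between $1/(2\sigma(E))$ and $2/\sigma(E)$.

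**Theorem 4.** *Under Assumption 1,*
$$\inf_{\tilde p}\sup_{G_0\in\mathcal D(E)}\mathbb E\|\tilde p-p_0\|^2\gtrsim n^{-d/(2d-1)},\qquad\inf_{\tilde G}\sup_{G_0\in\mathcal D(E)}\mathbb E\,\mathcal W_1(\tilde G,G_0)\gtrsim n^{-1/(2d-1)}.$$
*The infima are over all estimators, which may use $f_X$ and $E$. The constants depend on $d$, $E$ and $\|q\|_\infty$.*

## 5 Estimation by maximum likelihood

The vectors $z_i=y_ix_i$ have density $qp_0$. Let $P$ be their law and $P_n$ their empirical measure. Fix a Borel set $\Theta\supseteq S_0$. The choice $\Theta=\mathbb S$ is always allowed.

An NPMLE $\hat G$ is any measurable maximizer of $\prod_ip_G(z_i)$ over the probabilities carried by $\Theta$. The maximum is attained because the vectors $(p_G(z_i))_i$ form a polytope. The maximizer need not be unique, and our results hold for every choice. With $\hat p=p_{\hat G}$, the first-order condition reads
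$$P_n\big[(\hat p-p_G)/\hat p\big]\ge0\quad\text{for every probability }G\text{ carried by }\Theta.\tag{1}$$

### 5.1 Rates of convergence

**Theorem 5.** *Under Assumption 1, for every $G_0$ and every $n$,*
$$\mathbb E\int\big(\sqrt{\hat p}-\sqrt{p_0}\big)^2q\,d\sigma\le C(d,\|q\|_\infty)\,n^{-d/(2d-1)}.$$
*If (A2.1) also holds, then $\mathbb E\|\hat p-p_0\|^2\lesssim n^{-d/(2d-1)}$ and $\mathbb E\,\mathcal W_1^-(\hat G,G_0)\lesssim n^{-1/(2d-1)}$. Under Assumptions 1 and 2,*
$$\mathbb E\,\mathcal W_1(\hat G,G_0)\lesssim\frac{n^{-1/(2d-1)}}{\operatorname{dist}(S_0,-S_0)}.$$
*These last constants depend only on $d$, $\inf q$ and $\|q\|_\infty$.*

By Theorem 4, the rates for $p_0$ and for $\mathcal W_1$ are minimax up to constants. With a random intercept, one random slope and a normalized price coefficient, we have $d=3$. The rates are then $n^{-3/10}$ for demand and $n^{-1/5}$ for the law of tastes.

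### 5.2 Asymptotic normality

**Assumption 3.**
- (A3.1) $q$ is continuous on $\mathbb S$.
- (A3.2) $G_0$ has a density $f_0$ that is continuous and positive on an open set $\Omega$ with $G_0(\Omega)=1$.

Let $U=\{x:\ x^\perp\cap\Omega\ne\emptyset\}$ be the set of characteristics at which some type of agent is indifferent. If $\Omega$ is connected, then $U=\{0<p_0<1\}$. Let $\Phi$ be the standard normal distribution function.

**Theorem 6.** *Let $d\ge3$, and let Assumptions 1–3 hold. There are deterministic measurable functions $s_n:U\to(0,\infty)$ such that*
$$\int_U\ \sup_{y\in\mathbb R}\left|\,\mathbb P\left(n^{\frac d{4d-2}}\,\frac{\hat p(x)-p_0(x)}{s_n(x)}\le y\right)-\Phi(y)\right|d\sigma(x)\longrightarrow0$$
*and*
$$\lim_{M\to\infty}\limsup_{n\to\infty}\ \sigma\{x\in U:\ s_n(x)\notin[1/M,M]\}=0.$$
*Outside $U$ the error is of smaller order: $\int_{\mathbb S\setminus U}(\hat p-p_0)^2d\sigma=o_P(r^2)$.*

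The NPMLE thus has no asymptotic bias. Its error has exact order $r$, however smooth $f_0$ is. The role of the dimension has a simple heuristic explanation. The estimator fluctuates on cells of diameter $h$, and the boundary of $H_x$ crosses about $h^{-(d-2)}$ of them. This number diverges exactly when $d\ge3$.

### 5.3 Confidence intervals

Since the limit is centered and normal, $s_n$ need not be estimated. We use the group $t$-statistic of [14]. See [2] for sample splitting in cube-root problems.

Fix $B\ge2$ and split a sample of size $Bn$ into $B$ equal parts. Let $\bar p(x)$ and $v(x)$ be the sample mean and sample standard deviation of the $B$ maximum likelihood estimates of $p_0(x)$. Set
$$I_n(x)=\Big[\bar p(x)\pm t_{B-1,1-\alpha/2}\,v(x)/\sqrt B\Big],$$
where $t_{B-1,1-\alpha/2}$ is the Student quantile.

**Corollary 7.** *Under the assumptions of Theorem 6,*
$$\int_U\big|\mathbb P(p_0(x)\in I_n(x))-(1-\alpha)\big|\,d\sigma(x)\to0,$$
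*and the length of $I_n$ has $L^2(\sigma)$ norm $O_P(r)$.*

In particular, coverage is asymptotically exact for a new product whose characteristics are drawn from any density on $U$.

Theorem 6 has three limitations. It gives convergence in measure in $x$, and not at a prescribed point. It does not assert that $s_n$ converges. Unlike the first bound of Theorem 5, it does not allow $q$ to vanish.

## 6 Appendix

We use the standard symmetrization, contraction, chaining and concentration inequalities in the forms given in [4, 11].

### 6.1 Proof of Proposition 1

Multiplication by $\chi$ is bounded on $W^{-d/2}$ and commutes with taking odd parts. This gives the first two claims of (i).

By Stirling's formula, $K^2$ equals $c(1-\Delta)^{-d/2}$ on odd functions, up to an operator that gains $d+1$ derivatives. The operator $(1-\Delta)^{-d/2}$ is pseudodifferential of order $-d$ [19], so its commutator with $\chi$ also gains $d+1$ derivatives. Therefore $T_\chi-T_\chi^*=K^{-1}[K^2,\chi]K^{-1}$ maps $L^2$ to $W^1$ and is compact.

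It remains to show that $[a,T_\chi^*]$ is compact. The functions $a$ with this property form a closed algebra. By the Stone–Weierstrass theorem, it suffices to treat $a(x)=x_kx_l$, a product of two coordinates.

For $|x|=1$ we have $\partial_{y_k}\partial_{y_l}\operatorname{sign}(x^\top y)=x_kx_l\,\Delta_y\operatorname{sign}(x^\top y)$ as distributions in $y\in\mathbb R^d$. Integrate against a smooth odd function $u(x)$ and restrict to $|y|=1$. All functions of $y$ involved are homogeneous of degree zero, so we get $\mathcal LKu=\Delta K(au)$, where $\mathcal L$ is a second-order differential operator on $\mathbb S$ with smooth coefficients. Hence $KaK^{-1}=\Delta^{-1}\mathcal L$ on odd functions, and
$$K[a,T_\chi^*]K^{-1}=[\Delta^{-1}\mathcal L,\chi]=\Delta^{-1}[\mathcal L,\chi]-\Delta^{-1}[\Delta,\chi]\Delta^{-1}\mathcal L.$$
This operator gains one derivative, which proves (i).

For (ii), take an even $\chi$ equal to 1 on $E$ and to 0 on $E'$. For $u\in V_E$ and $u'\in V_{E'}$ we have $T_\chi u=u$ and $T_\chi u'=0$. Thus $\langle u,au'\rangle=\langle u,(T_\chi^*a-aT_\chi)u'\rangle$. ∎

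### 6.2 Proofs of Lemma 2 and Proposition 3

**Proof of Lemma 2.** After dilation by $1/\ell$, the function $\rho_{\beta,\ell}$ converges to $\Delta^d[\vartheta(|y|^2)]$ on $\mathbb R^m$, which is not zero. This gives the first estimate.

The bound $\|f\|^2_{W^s}\lesssim\ell^{m-2s}\sum\omega_k^2$ holds for $s=\pm2d$ because the supports are disjoint. It extends to $|s|\le2d$ by interpolation. The case $s=-d/2$ is the upper bound on $\|Kf\|$. The lower bound follows from
$$\tfrac12\|f\|^2=\|f^-\|^2\lesssim\|f\|_{W^{d/2}}\|Kf\|.\qquad∎$$

**Proof of Proposition 3.** Let $\varphi$ be odd and 1-Lipschitz. Since $\|\varphi\|_{W^1}\lesssim1$,
$$\Big|\int\varphi\,d(G-G_0)\Big|\lesssim2^{-j}+|\langle K^{-1}A_j\varphi,p_G-p_0\rangle|\lesssim2^{-j}+2^{j(d/2-1)}\|p_G-p_0\|.$$
Optimizing over $j$ gives the first claim.

Let $d_\pm$ be the distance to $\pm S_0$, and put $\psi=(d_--d_+)/(d_-+d_+)$. This function is odd, is at most 1, equals 1 on $S_0$, and has Lipschitz constant $O(1/\operatorname{dist}(S_0,-S_0))$. Write a 1-Lipschitz function with $\|\varphi\|_\infty\le2$ as $\varphi^-+\varphi^+\psi+\varphi^+(1-\psi)$. The first two terms are odd and Lipschitz. The third contributes at most $2\int(1-\psi)\,dG=2\int\psi\,d(G_0-G)$. ∎

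### 6.3 Proof of Theorem 4

Let $G_*$ be uniform on $E$. Choose $M\simeq h^{-m}$ points $\beta_k$, at mutual distances larger than $2h$, in the concentric cap of half radius. For $\omega\in\{0,1\}^M$ and a small $c>0$, the measure
$$G_\omega=G_*+c\sum_k\omega_k\rho_{\beta_k,h}\,\sigma$$
belongs to $\mathcal D(E)$.

Wherever some $K\rho_{\beta_k,h}$ is nonzero, $p_{G_*}\gtrsim1$. By Lemma 2, the Kullback–Leibler divergence between the samples under $G_\omega$ and $G_*$ is at most
$$n\int\frac{(p_{G_\omega}-p_{G_*})^2}{p_{G_*}}\,q\,d\sigma\lesssim c^2nh^{m+d}M=c^2M.$$

The Varshamov–Gilbert bound provides $2^{M/8}$ vectors $\omega$ at mutual Hamming distances at least $M/8$. For two of them, Lemma 2 gives $\|p_{G_\omega}-p_{G_{\omega'}}\|\gtrsim cr$. Testing against $h\sum_k(\omega_k-\omega_k')\rho_{\beta_k,h}$ gives $\mathcal W_1(G_\omega,G_{\omega'})\gtrsim ch$. For $c$ small, Fano's inequality [21, Theorem 2.5] yields both bounds. ∎

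### 6.4 Proof of Theorem 5

Constants in this subsection depend only on $d$ and $\|q\|_\infty$, and we may assume that $n$ is large. Define
$$g_G=\frac{p_G-p_0}{p_G+p_0},\qquad D(G)^2=\int\frac{(p_G-p_0)^2}{p_G+p_0}\,q\,d\sigma,\qquad\mathcal G(b)=\{G:\ D(G)\le br\}.$$
Then $|g_G|\le1$, $Pg_G=-D(G)^2/2$ and $Pg_G^2\le D(G)^2$. Also, $D(G)^2$ dominates both $\int(\sqrt{p_G}-\sqrt{p_0})^2q\,d\sigma$ and $\frac12\int(p_G-p_0)^2q\,d\sigma$. We will use the identity
$$\frac{\hat p-p_0}{\hat p}=2g_{\hat G}-\frac{(\hat p-p_0)^2}{\hat p(\hat p+p_0)}.\tag{2}$$

Suprema over $G$ can be computed on a countable family of finitely supported measures. Indeed, the $z_i$ are a.s. in general position, so every $\beta$ is a limit of points of a fixed countable dense set that belong to the same hemispheres $H_{z_i}$.

Fix a dyadic number $t_0\simeq h^{m+1/2}$, and put $\delta_*=h^{1+1/(4m)}$.

#### 6.4.1 Thin bands

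**Lemma 8.** *Let $Q$ give mass $O(\delta^m)$ to every cap of radius $\delta\le1$. Let $\phi:[0,\infty)\to[0,t]$ be concave and nondecreasing. For every finite measure $G$,*
$$\int\big[\phi(G\{z^\top\beta>-\delta\})-\phi(G\{z^\top\beta>\delta\})\big]\,dQ(z)\lesssim t\delta.$$

**Proof.** Let $y\in\mathbb R^d$ satisfy $1\le|y|\le2$ and $|y/|y|-z|\le\delta$. The integrand at $z$ is at most
$$\phi(G\{y^\top\beta>-4\delta\})-\phi(G\{y^\top\beta>4\delta\}).\tag{3}$$
Average over these $y$ and use the bound on $Q$. It then suffices to bound the Lebesgue integral of (3) over $[-2,2]^d$.

Split $G$ into $2d$ measures, each carried by a set $\{e^\top\beta\ge d^{-1/2}\}$, where $e$ is a signed coordinate vector. By concavity, (3) is at most the sum of the same expressions for the pieces. For one piece, $F(y)=\phi(G\{y^\top\beta>0\})$ is nondecreasing in the direction $e$, and (3) is at most $F(y+4\sqrt d\,\delta e)-F(y-4\sqrt d\,\delta e)$. The integral of this difference along a line parallel to $e$ is at most $8\sqrt d\,\delta t$. ∎

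#### 6.4.2 The entropy of small choice probabilities

The point of the next lemma is the positive power of $t$ in the middle term.

**Lemma 9.** *Let $Q$ be carried by $n$ points and give mass $O(\delta^m)$ to every cap of radius $\delta\ge\delta_*$. For $t_0\le t\le1$ and $0<\varepsilon\le1$, the covering numbers of $\{p_G\wedge t:\ G\text{ a probability}\}$ satisfy*
$$\log\mathcal N\big(\varepsilon\sqrt t,L^2(Q)\big)\lesssim t^{-1/2}\log(2/\varepsilon)+t^{1/(2md)}\varepsilon^{-2m/d}+\delta_*\varepsilon^{-2}\log n.$$

**Proof.** We have $(p+p')\wedge t=(p\wedge t+p'\wedge t)\wedge t$. We may therefore split $G$ into a bounded number of pieces and cover each separately. Project $\mathbb S$ radially onto the boundary of $[-1,1]^d$, and assume that $G$ is carried by one face. The sets $H_z$ cut this face in half-spaces. The cells of level $j$ are its dyadic cubes of side $2^{-j}$.

*Step 1: reduction to small mass or small volume.* Let $s=2^{-j_1}\simeq t^{1/(2m)}$. Call a cell of level $j_1$ heavy if its mass exceeds $t$. Discard a heavy cell if, in each of the $2m$ coordinate directions, its row contains a heavy cell at least $m$ steps further.

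Suppose that a half-space meets a discarded cell. Move in the coordinate direction in which its defining affine function increases fastest. The increase over $m$ steps is at least the oscillation of that function on a cell. So the half-space contains the last heavy cell of that row, which is not discarded. It follows that discarding does not change $p_G\wedge t$.

Two pieces remain. The light cells have total mass $O(ts^{-m})=O(t^{1/2})$. The heavy cells that are kept number $O(s^{1-m})$, and their positions can be specified with $O(t^{-1/2})$ bits. It therefore suffices to treat measures of mass at most $\mu$, carried by a fixed set that contains at most $v2^{jm}$ cells of each level $j\ge j_1$, in the two cases
$$(\mu,v)\simeq(t^{1/2},1)\qquad\text{and}\qquad(\mu,v)\simeq(1,t^{1/(2m)}).\tag{4}$$

*Step 2: random rounding.* We adapt the multiscale form of Maurey's argument used in [1, 5]. Let $2^{-j_2}\simeq\delta_*$, so that $j_2>j_1$. Add a last level $j_2+1$, obtained by splitting the cells of level $j_2$ according to membership in $H_z$ for $z\in\operatorname{supp}Q$. It has $n^{O(1)}$ cells.

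Let $p^{(j)}(z)$ be the total mass of the cells of level $j$ contained in $H_z$, with $p^{(j_1-1)}=0$. These functions increase with $j$, and $p^{(j_2+1)}=p_G$ on $\operatorname{supp}Q$. Moreover,
$$p^{(j)}-p^{(j-1)}=\sum_{c\text{ of level }j}G(c)f_c,$$
where the $f_c$ are indicator functions that do not depend on $G$.

Define a real number $j_0$ and a number $M$ by $M=v2^{j_0m}=\mu2^{-j_0}\varepsilon^{-2}$. By (4),
$$M=v^{1/d}(\mu/\varepsilon^2)^{m/d}\lesssim t^{1/(2md)}\varepsilon^{-2m/d}.$$
Put
$$\kappa_{j_1}=\varepsilon^2,\qquad\kappa_j=\varepsilon^22^{j-|j-j_0|/2}\quad(j_1<j\le j_2),\qquad\kappa_{j_2+1}=\varepsilon^2/\delta_*.$$
For each cell $c$ of level $j$, replace $G(c)$ by $\kappa_jk_c$, where the $k_c$ are independent Poisson variables with means $G(c)/\kappa_j$. On $\operatorname{supp}Q$, the resulting function $\tilde p$ has mean $p_G$ and variance $\sum_j\kappa_j(p^{(j)}-p^{(j-1)})$.

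Let $\phi(y)=ty/(t+y)$. Using Chebyshev's inequality when $p_G>2t$, and then concavity, we get
$$\mathbb E(\tilde p\wedge t-p_G\wedge t)^2\le9\phi'(p_G)\operatorname{Var}\tilde p\le9\sum_j\kappa_j\big[\phi(p^{(j)})-\phi(p^{(j-1)})\big].$$
The $Q$-integral of the bracket is $O(t)$ for $j=j_1$. For $j>j_1$ it is $O(t2^{-j})$, by Lemma 8. Hence the expected squared error in $L^2(Q)$ is $O(t\varepsilon^2)$.

*Step 3: counting.* Let $n_j$ be our bound on the number of cells of level $j$, and let $M_j=\mu/\kappa_j$. Let $\pi$ be the law on integer arrays under which the entries are independent and geometric, with mean $M_j/n_j$ at level $j$. For the Poisson array $k$,
$$\mathbb E[-\log\pi(k)]\le H:=\sum_j\Big[n_j\log\Big(1+\frac{M_j}{n_j}\Big)+M_j\log\Big(1+\frac{n_j}{M_j}\Big)\Big].$$
The first level contributes $O(t^{-1/2}\log(2/\varepsilon))$, and the last $O(\delta_*\varepsilon^{-2}\log n)$. For the other levels, $n_j\wedge M_j\le M2^{-|j-j_0|/2}$ and $|\log(n_j/M_j)|\lesssim|j-j_0|$. Together they contribute $O(M)$.

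By Markov's inequality, some array has squared error $O(t\varepsilon^2)$ and satisfies $\pi(k)\ge e^{-3H}$. There are at most $e^{3H}$ arrays with the latter property. ∎

#### 6.4.3 A maximal inequality

Let $\gamma(y)=(y-p_0)/(y+p_0)$, and put $g_G^t=\gamma(p_G\wedge t)-\gamma(p_0\wedge t)$. Then $g_G^1=g_G$. Both $|g_G^t|$ and $|g_G^t-g_G^{t/2}|$ are at most $|g_G|$. Let $\epsilon_i$ be independent random signs.

**Lemma 10.** *There is $\eta=\eta(d)>0$ such that, for $b\ge1$ and dyadic $t\in[t_0,1]$,*
$$\Psi_t:=r^{-2}\,\mathbb E\sup_{G\in\mathcal G(b)}\Big|\frac1n\sum_i\epsilon_ig_G^t(z_i)\Big|\lesssim bt^\eta.$$

**Proof.** *The lowest level.* Let $\delta=h^{3/4}$. Move the mass of $G$ to the nearest points of a $\delta$-net, and round the weights down to multiples of $n^{-2}$. The result $\bar G$ takes at most $e^H$ values, where $H/n\lesssim h^{m/4}r^2\log n$. Moreover,
$$\bar G\{z^\top\beta>\delta\}\le p_G(z)\le\bar G\{z^\top\beta>-\delta\}+C/n.$$
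Since $p_0\gamma'\le2$, Lemma 8 with $Q=\sigma$ shows that the induced brackets for $g_G^{t_0}$ have $L^1(P)$ width $O(t_0\delta+1/n)=O(h^{1/4}r^2)$. Apply Bernstein's maximal inequality to the widths and to one representative of each bracket. This gives
$$\Psi_{t_0}\lesssim r^{-2}\big(br\sqrt{H/n}+H/n\big)+h^{1/4}\lesssim bh^{1/10}.$$

*The other levels.* Let $dQ=(t_0+p_0)^{-1}dP_n$. Its mean is at most $q\sigma$, and each observation contributes at most $1/(nt_0)$. Since $nt_0\delta_*^m\simeq h^{-1/4}$, Bernstein's inequality and a union bound show that $Q$ satisfies the hypothesis of Lemma 9, except with probability $O(\exp(-ch^{-1/4}))$. The exceptional event is negligible because the functions are bounded.

The difference $g_G^t-g_G^{t/2}$ is a function of $p_G\wedge t$ with Lipschitz constant $4/(t+p_0)$. Also $(t+p_0)^2\ge t(t_0+p_0)$. So Lemma 9 bounds the entropy of these differences at radius $4\varepsilon$ in $L^2(P_n)$.

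Put $\hat s^2=\sup_{\mathcal G(b)}P_ng_G^2$. Dudley's integral, truncated at $1/n$, bounds the conditional Rademacher average of the differences by a constant times
$$n^{-1}+n^{-1/2}\Big[\hat s\,t^{-1/4}(\log n)^{1/2}+t^{1/(4md)}\hat s^{1/d}+\delta_*^{1/2}(\log n)^{3/2}\Big].$$
We have
$$n^{-1/2}t_0^{-1/4}\lesssim rh^{1/8},\qquad n^{-1/2}r^{1/d}=r^2,\qquad n^{-1/2}\delta_*^{1/2}=r^2h^{1/(8m)}.$$
Summing over the dyadic levels in $(t_0,t]$ gives, for some $c=c(d)>0$,
$$\Psi_t\lesssim\big(t^{1/(4md)}+h^c\big)\big(b+\mathbb E\hat s/r\big).$$

By symmetrization and contraction, $\mathbb E\hat s^2\lesssim r^2(b^2+\Psi_1)$. The case $t=1$ therefore gives $\Psi_1\lesssim b+\Psi_1^{1/2}$. Hence $\Psi_1\lesssim b$ and $\mathbb E\hat s\lesssim br$. Finally, $h^c\lesssim t_0^\eta$ for $\eta$ small. ∎

#### 6.4.4 Conclusion

By (1) with $G=G_0$ and by (2), $P_ng_{\hat G}\ge0$. Thus $D(\hat G)^2\le2(P_n-P)g_{\hat G}$, which is the basic inequality for convex models [22].

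By Lemma 10 and Talagrand's inequality, with probability at least $1-e^{-y}$,
$$\sup_{\mathcal G(b)}|(P_n-P)g_G|\lesssim br^2+br\sqrt{y/n}+y/n.$$
Take $y=cb^2N$ with $c$ small. For $b$ larger than a constant, this gives $\mathbb P(br/2<D(\hat G)\le br)\le e^{-cb^2N}$. Summing over dyadic $b$, we obtain
$$\mathbb ED(\hat G)^2\lesssim r^2.\tag{5}$$
The remaining claims follow from Proposition 3 and Jensen's inequality. ∎

### 6.5 Proof of Theorem 6

Assumptions 1–3 are now in force, and constants may depend on $G_0$ and $q$. Put
$$u_G=\frac{p_G-p_0}r,\qquad\hat u=u_{\hat G},\qquad w=\frac q{2p_0(1-p_0)}.$$
The weight $w$ is even and continuous, with values in $[2\inf q,\infty]$. It is bounded on the band of any cap contained in $\Omega$. For odd $u$ we have $\int u^2q/p_0\,d\sigma=\|u\|_w^2$.

For every $\delta>0$,
$$|p_G(z)-p_0(z)|\le\mathcal W_1(G,G_0)/\delta+G_0\{|z^\top\beta|\le\delta\}.$$
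So Proposition 3 gives, for each fixed $b$,
$$\sup_{G\in\mathcal G(b)}\big(\mathcal W_1(G,G_0)+\|p_G-p_0\|_\infty\big)\to0.\tag{6}$$
Symmetrizing the integral that defines $D$, we deduce that for every fixed $M$, uniformly on $\mathcal G(b)$,
$$\frac{D(G)^2}{r^2}=\int\frac{u_G^2\,q\,d\sigma}{(p_G+p_0)(2-p_G-p_0)}\ge(1-o(1))\int u_G^2\Big(\frac w2\wedge M\Big)d\sigma.\tag{7}$$

#### 6.5.1 Gaussian processes

Let $\mathcal U(\mu,b)$ be the set of functions $u=K\nu/r$ such that $\nu$ has mass zero, $\|\nu\|_{TV}\le\mu$ and $\|u\|\le b$.

**Lemma 11.** *Let $\xi$ be a centered linear Gaussian process on $L^2_{\rm odd}$ with $\mathbb E\xi(u)^2\le\|u\|^2/N$. It has a linear version that is continuous on each $\mathcal U(\mu,b)$. The following hold uniformly in $n$ and $\xi$.*

*(i) $|\xi(u)|\le\Xi\,(1+\|u\|)$ on $\mathcal U(4,\infty)$, where $\Xi$ has bounded moments of every order.*

*(ii) For fixed $b$, $\mathbb E\sup_{\mathcal U(\mu,b)}|\xi|\to0$ as $\mu\to0$.*

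*(iii) For fixed $b$, $\mathbb E\sup_{u\in\mathcal U(2,b)}|\xi(u-\mathcal M_{\alpha h}u)|\to0$ as $\alpha\to0$.*

**Proof.** Put $y_j=2^jh$ and $\theta=1/(2d)$. We claim that, for $u\in\mathcal U(\mu,\infty)$,
$$|\xi(\Lambda_ju)|\le\Xi_j\min\big\{y_j^{m/2}\|\Lambda_ju\|,\ y_j^{-1/4}\mu^{1-\theta}\|u\|^\theta\big\},\tag{8}$$
where each moment of $\Xi_j$ is bounded uniformly in $j$ and $n$.

Let $\Pi_j$ be the projection onto the harmonics with degrees in $[2^{j-1},2^{j+1}]$. Its rank is $O(2^{jm})$, which gives the first bound.

For the second, write $\xi(\Lambda_ju)=\int B_j\,\Lambda_j\nu^-\,d\sigma$, where $B_j(\beta)=\xi(\Pi_jK\delta_\beta)/r$. This Gaussian field has variance $O(2^{-j}/(Nr^2))=O(1/y_j)$. The function $\Lambda_j\nu^-$ has $L^1$ norm $O(\mu)$ and $L^2$ norm $O(y_j^{d/2}\|u\|)$. By interpolation, its norm in the dual of $L^{4d}$ is $O(\mu^{1-\theta}\|u\|^\theta y_j^{1/4})$. Hölder's inequality proves (8).

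The series $\sum_j\xi(\Lambda_ju)$ thus converges uniformly on each $\mathcal U(\mu,b)$, and defines the version. Summing (8) gives (i) and (ii). For (iii), use in addition Bernstein's inequality $\|\Lambda_j(u-\mathcal M_{\alpha h}u)\|\lesssim\alpha y_j\|u\|$. ∎

A process defined on a closed subspace is covered by this lemma after composition with the orthogonal projection.

#### 6.5.2 Expansion of the likelihood

For dyadic $\tau\le1/2$, define
$$\Gamma_n(G)=\frac2{r^2}(P_n-P)g_G,\qquad\xi_n^\tau(u)=\frac1r(P_n-P)\Big[\mathbf 1_{p_0\ge\tau}\frac u{p_0}\Big].$$

**Lemma 12.** *Fix $b\ge1$ and $\tau$.*

*(i) For each Borel set $A\subseteq\{p_0\ge\tau\}$, $\ \mathbb E\sup_{\mathcal G(b)}|(P_n-P)[\mathbf 1_Au_G^2/p_0^2]|\to0$.*

*(ii) $\limsup_n\mathbb E\sup_{\mathcal G(b)}|\Gamma_n(G)-\xi_n^\tau(u_G)|\lesssim b\tau^\eta$.*

*(iii) The process $\xi_n^\tau$ can be coupled with a centered Gaussian process $\xi$ of the same covariance so that $\sup_{\mathcal U(2,b)}|\xi_n^\tau-\xi|\to0$ in probability. The coupling does not depend on $b$.*

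**Proof.** On $\{p_0\ge\tau\}$, $g_G$ tends to zero uniformly, by (6). There we have $ru_G/p_0=2g_G/(1-g_G)$. Hence $(ru_G/p_0)^2$ and $2g_G-ru_G/p_0$ are functions of $g_G$ that vanish at zero and have Lipschitz constant $o(1)$. Contraction and Lemma 10 give (i), and show that this region contributes $o(1)$ in (ii).

On $\{p_0<\tau\}$, (6) gives $g_G=g_G^{2\tau}$ for large $n$. Contraction and Lemma 10 then complete the proof of (ii).

For (iii), let $k=\mathbf 1_{p_0\ge\tau}/p_0$. Let $\Pi$ average over the cells of a partition of $\mathbb S$ with diameters $\lesssim\delta_*$ and measures $\simeq\delta_*^m$. The functions $k(\mathbf 1_{H_\beta}-\Pi\mathbf 1_{H_\beta})$, $\beta\in\mathbb S$, are bounded and have second moments $O(\delta_*)$. Their bracketing numbers are polynomial, uniformly in $n$, because $\Pi$ is a positive contraction. The expected supremum of $|P_n-P|$ over them is therefore
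$$O\Big(\sqrt{\delta_*\log n/n}+\log n/n\Big)=o(r^2).$$
Integrating in $\beta$ against $\nu$ shows that $\sup_u|\xi_n^\tau(u-\Pi u)|\to0$ in probability. Dudley's bound gives the same for $\xi$.

It remains to couple the finite-dimensional parts. By Zhai's theorem [23, Theorem 1.1], a normalized sum of $n$ i.i.d. centered vectors of $\mathbb R^J$, with norms at most $L$, is within $5\sqrt JL(1+\log n)/\sqrt n$ of the Gaussian of the same covariance in quadratic Wasserstein distance. Apply it to the centered versions of the vectors $(k(z_i)\mathbf 1_c(z_i)/\sqrt{\sigma(c)})_c$. Both $J$ and $L^2$ are $O(\delta_*^{-m})$, so the distance is $O(h^{1/4}\log n)$. Since $\|\Pi u\|\le b$, this proves (iii). ∎

#### 6.5.3 Localization

The next lemma cuts a perturbation of $G_0$ into admissible local pieces without increasing its norm. It is an analogue of the IMS localization formula for Schrödinger operators [7].

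**Lemma 13.** *Let $\chi_1,\dots,\chi_L$ be nonzero smooth functions with values in $[0,1)$ and disjoint supports in $\Omega$. Put $\chi=\sum_l\chi_l$ and $c=(1-\max\chi)/2$. Fix an even continuous weight $a>0$, a compact operator $\mathcal T$ on $L^2_{\rm odd}$, and $b,\varepsilon>0$.*

*For large $n$, one can measurably associate to each probability $G$ with $\|u_G\|\le b$ signed measures $\nu_l$, of mass zero and carried by $\operatorname{supp}\chi_l$, such that, with $u_l=K\nu_l/r$:*

*(i) $\nu_l\ge-(1-c)G_0$ and $\sum_l\|\nu_l-\chi_l(G-G_0)\|_{TV}\le\varepsilon$;*

*(ii) $\sum_l\|u_l\|_a^2$ and $\|\sum_lu_l\|_a^2$ are both at most $\|u_G\|_a^2+\varepsilon$;*

*(iii) $\|\mathcal Tu_l\|\le\varepsilon$.*

**Proof.** Take a smooth $\zeta$ with values in $[0,1]$, equal to 1 on $S_0$ and to 0 on $-S_0$. Then
$$\int(1-\zeta)\,dG\le\int(\zeta-\check\zeta)\,d(G_0-G)=-r\langle K^{-1}(\zeta-\check\zeta),u_G\rangle\lesssim rb.$$
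Put $v=K(\zeta G-G_0)/r$. The difference $u_G-v$ is the image by $K$ of a measure of bounded mass. It therefore stays in a fixed compact subset of $L^2$.

Let $\Pi$ be the orthogonal projection, for $\langle\cdot,\cdot\rangle_a$, onto the odd polynomials of degree at most $k$. Put $y=(I-\Pi)v$. In this proof, $o_k(1)$ denotes a quantity that tends to zero as $k\to\infty$, uniformly in $n$ and $G$. Since $I-\Pi$ is an orthogonal projection that tends strongly to zero,
$$\|y\|_a\le\|u_G\|_a+o_k(1),\qquad\|\mathcal T'y\|=o_k(1)\ \text{ for each compact }\mathcal T'.\tag{9}$$

Let $T_l=T_{\chi_l+\check\chi_l}$, and define
$$\tilde\nu_l=\chi_l(G-G_0)-2r\chi_l\,(K^{-1}\Pi v)\,\sigma.$$
We have $(\chi_l+\check\chi_l)(\zeta G-G_0)=\chi_l(G-G_0)$, and $K(\check\chi_lf)=K(\chi_lf)$ for odd $f$. Hence $K\tilde\nu_l/r=T_ly$. The mass of $\tilde\nu_l$ is $r\langle K^{-1}(\zeta-\check\zeta),T_ly\rangle$, which is $r\,o_k(1)$ by (9). Subtract the multiple of $\chi_l\sigma$ that has this mass, and call the result $\nu_l$. Then $u_l=T_ly+o_k(1)$ in $L^2$, and (9) gives (iii) for $k$ large.

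The function $\psi=(1-\sum_l(\chi_l+\check\chi_l)^2)^{1/2}$ is smooth and even, and $\sum_lT_l^2+T_\psi^2=I$. Proposition 1 and (9) give
$$\sum_l\|T_ly\|_a^2+\|T_\psi y\|_a^2=\|y\|_a^2+o_k(1).$$
They also give $\langle T_ly,T_{l'}y\rangle_a=o_k(1)$ for $l\ne l'$, because $T_lT_{l'}=0$. This proves (ii) for $k$ large.

Fix such a $k$. The measure $\nu_l-\chi_l(G-G_0)$ has a density that is uniformly $O(r)$, and $f_0$ is bounded below on $\operatorname{supp}\chi_l$. So (i) holds for large $n$. ∎

#### 6.5.4 The Gaussian problem on one cap

For a cap $E\subset\Omega$, let
$$\mathcal C_E=\{K\nu/r:\ \nu\text{ carried by }E,\ \nu(E)=0,\ \nu\ge-G_0\}.$$
This set is compact and convex, and contains 0. Let $\xi$ be a centered Gaussian process on $V_E$ with covariance $\langle\cdot,\cdot\rangle_w/N$. Let $F=F_E$ be the maximizer over $\mathcal C_E$ of
$$J(u)=\xi(u)-\tfrac12\|u\|_w^2.$$
By Lemma 11 (i), $\|F\|$ and $J(F)$ have bounded moments. By strong concavity,
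$$\|u-F\|_w^2\le2\big(J(F)-J(u)\big),\qquad u\in\mathcal C_E.\tag{10}$$
Let $U_E$ be the band of the cap that is concentric with $E$ and has half its radius.

**Lemma 14.**

*(i) $\mathbb E\|\mathcal TF\|\to0$ for every compact operator $\mathcal T$.*

*(ii) $\lim_{\alpha\to0}\limsup_n\mathbb E\|F-\mathcal M_{\alpha h}F\|=0$.*

*(iii) $\|\mathbb EF\|\to0$.*

*(iv) For $e\in L^2$, $\ \mathbb E|\langle F-\mathbb EF,e\rangle|^3\lesssim N^{-3/2}\|\Pi_Ee\|^3$, with a constant that does not depend on $E$.*

*(v) There is $c_0>0$ with the following property. For every $\varepsilon>0$ there is $c_1>0$ such that, for large $n$ and all $x\in U_E$ outside a set of measure $\varepsilon$,*
$$\inf_{y\in\mathbb R}\mathbb P(|F(x)+y|\ge c_1)\ge c_0.$$

**Proof.** Take $a=w\wedge M$, with $M$ so large that $a=w$ on the band of $E$. Write $\xi(u)=N^{-1/2}\mathbb W(\sqrt a\,u)$, where $\mathbb W$ is a white noise on $\mathbb S$.

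*Proof of (i).* Fix $\varepsilon>0$, and take $b$ such that $\mathbb E[J(F)\mathbf 1_{\|F\|>b}]\le\varepsilon$. Write $F=K\nu/r$. When $\|F\|\le b$, apply Lemma 13 to $G_0+\nu$, with a single function $\chi$ supported in the interior of $E$. Call the resulting function $F^\circ$. Put $F^\circ=0$ otherwise.

Then $F^\circ\in\mathcal C_E$, and its norm has a bound that does not depend on $\chi$. On $\{\|F\|\le b\}$,
$$\|(1-\chi)\nu\|_{TV}\le2\int_E(1-\chi)\,dG_0-\int\chi\,d\nu,\qquad\int\chi\,d\nu=\int(\chi-\check\chi)\,d\nu=O(r).$$
Choose $\chi$ with $\int_E(1-\chi)\,dG_0$ small, and take the tolerance in Lemma 13 small. Lemma 11 (ii) and Lemma 13 (ii) then give
$$\mathbb EJ(F^\circ)\ge\mathbb EJ(F)-3\varepsilon\tag{11}$$
for large $n$. By (10), $\mathbb E\|F-F^\circ\|^2\lesssim\varepsilon$. Now (i) follows from Lemma 13 (iii).

*Proof of (ii).* The density $f_0$ is positive and uniformly continuous on $E$. By Lemma 13 (i), $RF^\circ\in\mathcal C_E$ for all rotations $R$ in a neighborhood of $I$ that does not depend on $n$. Since $a$ is continuous, $\|RF^\circ\|_a-\|F^\circ\|_a\to0$ uniformly as $R\to I$.

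Thus $\mathcal M_{\alpha h}F^\circ\in\mathcal C_E$ for large $n$. For small $\alpha$, Lemma 11 (iii) gives $\mathbb EJ(\mathcal M_{\alpha h}F^\circ)\ge\mathbb EJ(F^\circ)-\varepsilon$. By (10) and (11), $\mathbb E\|F-\mathcal M_{\alpha h}F\|^2\lesssim\varepsilon$.

*Proof of (iii).* Let $F_R^\circ$ be constructed like $F^\circ$, from the white noise $f\mapsto\mathbb W(Rf)$. It has the same law as $F^\circ$. The process
$$u\mapsto\xi(Ru)-N^{-1/2}\mathbb W\big(R(\sqrt a\,u)\big)$$
has variance at most $\|\sqrt a-R\sqrt a\|_\infty^2\|u\|^2/N$. By Lemma 11 (i), there is $\alpha>0$, independent of $n$, such that $RF_R^\circ\in\mathcal C_E$ and $\mathbb EJ(RF_R^\circ)\ge\mathbb EJ(F^\circ)-\varepsilon$ whenever $\|R-I\|\le\alpha$.

Then (10) and (11) give $\|\mathbb EF-R\,\mathbb EF^\circ\|\lesssim\sqrt\varepsilon$. Averaging over $R$ gives $\|\mathbb EF-\mathcal M_\alpha\mathbb EF\|\lesssim\sqrt\varepsilon$. Since $\mathcal M_\alpha$ is compact, (i) shows that $\mathcal M_\alpha\mathbb EF\to0$.

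*Proof of (iv).* Adding $N^{-1/2}\langle f,\cdot\rangle_w$ to $\xi$ moves $F$, within $V_E$, by at most $N^{-1/2}\|f\|_w$ in the norm $\|\cdot\|_w$. This follows from (10). So $\langle F,e\rangle$ is Lipschitz along the Cameron–Martin space, with constant $O(N^{-1/2}\|\Pi_Ee\|)$. Gaussian concentration gives the claim.

*Proof of (v).* Let $\ell=\kappa h$, where $\kappa$ is a large constant. Rotate a maximal $3\ell$-separated subset of $\mathbb S$ by an independent uniform rotation. Keep the points $\beta_k$ that fall in the cap $E'$ concentric with $E$ and of three quarters its radius. Put
$$e_\beta=c\,\ell^{-(m+d)/2}K\rho_{\beta,\ell}.$$
By Lemma 2, $c$ can be chosen so that $\|\sum_k\omega_ke_{\beta_k}\|_w^2\le\sum_k\omega_k^2$ for all $\omega$. Given the points, we can therefore write $\xi$ as $N^{-1/2}\sum_k\omega_k\langle e_{\beta_k},\cdot\rangle_w$ plus an independent Gaussian process, with i.i.d. standard normal $\omega_k$.

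Let $\omega_k'=-\omega_k$ if $|\omega_k|\le1$, and $\omega'_k=\omega_k$ otherwise. This substitution preserves the law of the noise, so the new maximizer $F'$ has the law of $F$. It adds $\langle s,\cdot\rangle_w$ to $\xi$, where
$$s=N^{-1/2}\sum_k(\omega_k'-\omega_k)e_{\beta_k}.$$
We have $\|s\|\lesssim1$. Also $s=Kf/r$, where $f$ is supported in $E$, has integral zero, and satisfies $|f|\le\theta f_0$ with $\theta\simeq\kappa^{-m-1/2}$.

The function $F''=F'-s$ maximizes $J$ over $\mathcal C_E-s$. The bound on $f$ gives $(1-\theta)F''\in\mathcal C_E$ and $(1-\theta)F\in\mathcal C_E-s$. Adding the two first-order conditions, we get
$$\|F''-F\|_w^2\le\theta\big[\xi(F)+\xi(F'')-2\langle F,F''\rangle_w\big].$$
By Lemma 11 (i),
$$\mathbb E\|F'-F-s\|^2\lesssim\kappa^{-m-1/2}.\tag{12}$$

Now fix $x\in U_E$. The function $\beta\mapsto e_\beta(x)^2$ depends only on $x^\top\beta$, is supported in $\{|x^\top\beta|\le\ell\}$, and has integral $\simeq1$. Each of the parallels in this support has a fixed fraction of its measure in $E'$. Averaging over the rotation therefore gives $\mathbb E\sum_ke_{\beta_k}(x)^2\gtrsim\ell^{-m}$.

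The same sum has $O(\ell^{1-m})$ nonzero terms, each $O(1/\ell)$, so it is always $O(\ell^{-m})$. Hence $\mathbb Es(x)^2\gtrsim\kappa^{-m}$ and $\mathbb Es(x)^4\lesssim\kappa^{-2m}$. By the Paley–Zygmund inequality,
$$\mathbb P\big(|s(x)|\ge4c_0\kappa^{-m/2}\big)\ge4c_0$$
for a constant $c_0$ that does not depend on $\kappa$ or $x$.

Together with (12) and Markov's inequality, this gives $\mathbb P(|F'(x)-F(x)|\ge2c_0\kappa^{-m/2})\ge2c_0$ for all $x\in U_E$ outside a set of measure $O(\kappa^{-1/2})$. Since $F'$ and $F$ have the same law, (v) follows with $\kappa$ large and $c_1=c_0\kappa^{-m/2}$. ∎

#### 6.5.5 Decomposition into independent terms

**Lemma 15.** *For every $\varepsilon>0$ there is $\mu>0$ with the following property. Let $E_1,\dots,E_L\subset\Omega$ be disjoint caps with $G_0(\bigcup_lE_l)\ge1-\mu$. Then the sample can be coupled with mutually independent copies $F_l$ of the $F_{E_l}$ so that*
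$$\limsup_n\mathbb P\Big(\Big\|\hat u-\sum_lF_l\Big\|>\varepsilon\Big)\le\varepsilon.$$

**Proof.** By (5), we can choose $b\ge1$ such that $\hat G\in\mathcal G(b)$ with probability at least $1-\varepsilon/2$. We work on this event. The number $\mu$ is chosen in Step 4.

Given the caps, take $a=w\wedge M$ with $a=w$ on all their bands. Take a small dyadic $\tau'$ such that $w\ge2M$ outside $A=\{\tau'\le p_0\le1-\tau'\}$. Write $\xi_n=\xi_n^{\tau'}$. On $\sum_lV_{E_l}$, its covariance is $\langle\cdot,\cdot\rangle_a/N$.

*Step 1: independent noises.* Couple $\xi_n$ with $\xi$ by Lemma 12 (iii). Consider $(u_1,\dots,u_L)\mapsto\xi(\sum_lu_l)$ on the Hilbert sum of the spaces $(V_{E_l},\|\cdot\|_a)$. By Proposition 1 (ii), its covariance is $(I+\mathcal T)/N$ with $\mathcal T$ compact. On an extended probability space, it is therefore the composition of $(I+\mathcal T)^{1/2}$ with a process $\sum_l\xi_l(u_l)$, where the $\xi_l$ are independent and have covariances $\langle\cdot,\cdot\rangle_w/N$.

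The operator $(I+\mathcal T)^{1/2}-I$ is compact, so it is the sum of a finite-rank operator and one of arbitrarily small norm. The first contributes $O_P(N^{-1/2})$ on bounded sets. The second is controlled by Lemma 11 (i). Hence $\xi_n-\xi_l\to0$ in probability, uniformly on bounded subsets of $\mathcal C_{E_l}$.

Let $J_l$ and $F_l$ be the objective and the maximizer built from $\xi_l$, and put $F=\sum_lF_l$. Proposition 1 (ii) and Lemma 14 (i) make the cross terms in $\|F\|_a^2$ negligible. Thus
$$\xi_n(F)-\tfrac12\|F\|_a^2=\sum_lJ_l(F_l)+o_P(1).\tag{13}$$

*Step 2: the first-order condition.* We have $F=u_{G'}$ for a probability $G'$ carried by $S_0$. It satisfies $p_{G'}=p_0$ outside $A$, and $D(G')\le r\|F\|_a=O_P(r)$.

Use (2), and keep its last term only on $A$. By (6), Lemma 12 (i) and (7),
$$\frac1{r^2}P_n\frac{\hat p-p_0}{\hat p}\le\Gamma_n(\hat G)-\frac{D(\hat G)^2}{r^2}-\frac12\int_A\hat u^2w\,d\sigma+o_P(1)\le\Gamma_n(\hat G)-\|\hat u\|_a^2+o_P(1).$$
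Next, write $1/\hat p=1/p_0-(\hat p-p_0)/(p_0\hat p)$. Apply Lemma 12 (i) to $\hat G$, $G'$ and their midpoint. By polarization,
$$\frac1{r^2}P_n\frac{p_{G'}-p_0}{\hat p}=\xi_n(F)-\langle\hat u,F\rangle_a+o_P(1).$$
By (1), the first left-hand side is at least the second. Rearranging and using (13), we obtain
$$\tfrac12\|\hat u-F\|_a^2\le\Gamma_n(\hat G)-\tfrac12\|\hat u\|_a^2-\sum_lJ_l(F_l)+o_P(1).\tag{14}$$

*Step 3: localization of $\hat G$.* Choose functions $\chi_l$ supported in $E_l$ such that $\int(1-\chi)\,dG_0\le2\mu$. Apply Lemma 13 to $\hat G$ with tolerance $\mu\le1$. It gives functions $u_l\in\mathcal C_{E_l}$, whose sum is $u^\circ=u_{G^\circ}$ for a probability $G^\circ$. Since $J_l(F_l)\ge J_l(u_l)$, (14) and Lemma 13 (ii) give
$$\tfrac12\|\hat u-F\|_a^2\le\Gamma_n(\hat G)-\xi_n(u^\circ)+\mu+o_P(1).\tag{15}$$
By (7), $\|\hat u\|_a^2\le3b^2$ for large $n$. Hence $G^\circ\in\mathcal G(2b)$. By (6) and Lemma 13 (i), $\|\hat G-G^\circ\|_{TV}\le6\mu$ for large $n$. So $\hat u-u^\circ\in\mathcal U(6\mu,Cb)$, where $C$ does not depend on the caps.

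*Step 4: choice of the constants.* For a dyadic $\tau$, and with $\tau'\le\tau$, write
$$\begin{aligned}\Gamma_n(\hat G)-\xi_n(u^\circ)={}&\big[\Gamma_n(\hat G)-\xi_n^\tau(\hat u)\big]+\big[\xi_n^\tau(u^\circ)-\Gamma_n(G^\circ)\big]\\&+\big[\Gamma_n(G^\circ)-\xi_n^{\tau'}(u^\circ)\big]+\xi_n^\tau(\hat u-u^\circ).\end{aligned}$$
By Lemma 12 (ii), the three brackets are asymptotically $O(b\tau^\eta)$ in mean. First choose $\tau$ to make them small. Then choose $\mu$ to make the last term small in probability, by Lemma 12 (iii) and Lemma 11 (ii). Both choices depend on $b$ and $\varepsilon$, and not on the caps. Since $a\ge2\inf q$, the lemma follows from (15). ∎

By Vitali's covering theorem, families of caps as in Lemma 15 exist. Their radii can be taken arbitrarily small. Alternatively, the family can be chosen to contain any prescribed cap of $\Omega$.

#### 6.5.6 Conclusion

Let $\mathfrak d_n(x)$ be the bounded-Lipschitz distance from the law of $\hat u(x)$ to the set of centered normal laws.

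*Normality.* We show that $\int\mathfrak d_n\,d\sigma\to0$. Fix $\varepsilon>0$. Lemma 15 for one family of caps, together with Lemma 14 (ii), gives $\alpha>0$ such that $\|\hat u-\mathcal M_{\alpha h}\hat u\|\le3\varepsilon$ with probability at least $1-3\varepsilon$, for large $n$.

Keep this $\alpha$, and apply Lemma 15 again with caps $E_l$ of radii at most $\varrho$. Let $e_x$ be the kernel of $\mathcal M_{\alpha h}$ at $x$. The variables
$$Y_l(x)=\langle F_l-\mathbb EF_l,e_x\rangle$$
are independent and centered. By Lemma 14 (iii), $\|\hat u-\sum_lY_l\|\le5\varepsilon$ with probability at least $1-5\varepsilon$, for large $n$.

Lindeberg's replacement argument bounds the bounded-Lipschitz distance between $\sum_lY_l(x)$ and the centered normal law of the same variance by $C(\sum_l\mathbb E|Y_l(x)|^3)^{1/3}$. With $\tilde e_x=N^{-1/2}e_x$, Lemma 14 (iv) gives
$$\sum_l\mathbb E|Y_l(x)|^3\lesssim\sum_l\|\Pi_{E_l}\tilde e_x\|^3.$$

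Fix $x$. We have $\|\tilde e_x\|^2\lesssim\alpha^{-m}$, and $\tilde e_x\to0$ weakly because its support shrinks to a point. Consider any fixed finite family of caps that are disjoint from each other and from each other's antipodes. By Proposition 1 (ii), the projections of $\tilde e_x$ onto the corresponding spaces are asymptotically orthogonal. Therefore
$$\limsup_n\sum_E\|\Pi_E\tilde e_x\|^2\lesssim\alpha^{-m}.\tag{16}$$

If $E_l$ does not meet $x^\perp$, then $\Pi_{E_l}\tilde e_x=0$ for large $n$. If it does, we use $d\ge3$. Rotate $E_l$ in a two-dimensional subspace of $x^\perp$ that contains the projection of its center. This produces $\gtrsim1/\varrho$ copies to which (16) applies. These rotations fix $e_x$, so all the copies give projections of the same norm. Thus $\limsup_n\|\Pi_{E_l}\tilde e_x\|^2\lesssim\varrho\,\alpha^{-m}$.

Combining this with (16) for the family $(E_l)$, we get
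$$\limsup_n\sum_l\mathbb E|Y_l(x)|^3\lesssim\varrho^{1/2}\alpha^{-3m/2}.$$
Since bounded-Lipschitz distances are bounded, Fatou's lemma yields
$$\limsup_n\int\mathfrak d_n\,d\sigma\lesssim\varepsilon+\varrho^{1/6}\alpha^{-m/2}.$$
Let $\varrho\to0$ and then $\varepsilon\to0$.

*The scale.* Let $s_n(x)$ be the first positive rational, in a fixed enumeration, such that the centered normal law with this standard deviation attains $\mathfrak d_n(x)$ within $1/n$. By Theorem 5, $\int\mathbb E\hat u(x)^2d\sigma(x)\lesssim1$. It follows that $\limsup_n\sigma\{s_n>M\}\lesssim M^{-2}$.

For the lower bound, fix a cap $E\subset\Omega$ and $\varepsilon>0$, and take $c_0$ and $c_1$ from Lemma 14 (v). Apply Lemma 15, with a much smaller tolerance, to a family that contains $E$. The other terms of the sum are independent of $F_E$. So, for large $n$,
$$\mathbb P(|\hat u(x)|\ge c_1/2)\ge c_0/2$$
for all $x\in U_E$ outside a set of measure $2\varepsilon$. Since $\mathfrak d_n\to0$ in measure, $s_n$ is bounded below by a positive constant on $U_E$, outside a set of measure $3\varepsilon$. The set $U$ is a countable union of sets $U_E$, so the second claim of the theorem follows.

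Where $s_n$ is bounded below, a small bounded-Lipschitz distance to the normal law implies a small Kolmogorov distance. This gives the first claim. The last claim follows from Lemma 15, because every $F_l$ vanishes outside $U$. ∎

### 6.6 Proof of Corollary 7

By Theorem 6, every subsequence has a further subsequence along which, for a.e. $x\in U$, the $B$ estimation errors divided by $rs_n(x)$ converge to independent standard normal variables. The $t$-statistic does not depend on this common scale, so it converges to Student's law with $B-1$ degrees of freedom. Dominated convergence gives the statement on coverage. The statement on length follows from Theorem 5. ∎
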